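\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\MM}{\mathcal M}
\newcommand{\til}{\widetilde}
\newcommand{\vre}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Var}{\operatorname{Var}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title[Ergodicity with positive exponents]{Ergodicity for periodic translation surfaces with positive Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

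\begin{document}

\begin{abstract}
We give a criterion for ergodicity in almost every direction on a $\Z$-cover of a translation surface, which applies when the class defining the cover is expanded by the Teichm\"uller flow. We deduce that the billiard in a strip with periodic barriers, known to be non-ergodic when there is one barrier per period, is ergodic when there are many, with rationally independent endpoints.
\end{abstract}

\maketitle

\section{Introduction}

On a compact translation surface the straightline flow is ergodic in almost every direction \cite{KMS}. On a $\Z$-cover $\til M\to M$ without drift it is recurrent in almost every direction \cite{HoWe}, and the basic question is whether it is also ergodic.

Hubert and Weiss \cite{HuWe} proved that it is, if $\til M$ is a lattice surface with an infinite strip. In that case the class defining the cover has a finite orbit under the affine group. Later positive results \cite{RT,FS,CR,ABT}, up to the recent theorem of Berk and Lanneau \cite{BL} on slit covers, rely on vanishing exponents, on symmetries, or on discontinuities in general position. They find essential values at close returns along which the cocycle stays bounded. For unramified covers whose class has a positive Lyapunov exponent, the published results on almost every direction are negative. Fr\k{a}czek and Ulcigrai \cite{FU} proved non-ergodicity for a strip with one barrier per period and for the wind-tree model; see also \cite{FH}. We show that, even among strips with barriers, a positive exponent is no obstruction to ergodicity.

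Here is the terminology we need. Let $M$ be a compact translation surface of area one, let $\MM$ be its orbit closure under $G=\SL(2,\R)$, and let $\nu$ be the affine probability measure on $\MM$ \cite{EM,EMM}. A {\em block} is a flat symplectic subbundle $V$ of $H^1(\,\cdot\,;\R)$ over $\MM$, of dimension $2d\geq4$, which is defined over $\Q$, is symplectically orthogonal to $[dx]$ and $[dy]$, and has monodromy Zariski dense in $\Sp(V)$. Each primitive $w$ in the lattice $V_\Z$ of integer classes defines a connected unramified $\Z$-cover $\til M_w$ without drift.

We attach two numbers to a block. The first is the top Lyapunov exponent $\lambda>0$ of the Kontsevich--Zorich cocycle on $V$. For the second, cut $x\in\MM$ into zippered rectangles over a horizontal segment $I_0$ (specified in \S\ref{sec:towers}). Let $\hat x\to x$ be the cover defined by the kernel of $\pi_1(x)\to V^*$. Lift $p\in x$ to $\hat p\in\hat x$, and let $N_T(x,p)$ be the number of times in $[-T,T]$ at which the vertical trajectory of $\hat p$ meets the horizontal cross-section through $\hat p$ of its lifted rectangle. The {\em return exponent} of $V$ is
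$$\rho=\liminf_{T\to\infty}\frac1{\log T}\iint\log N_T(x,p)\,dp\,d\nu(x).$$

\begin{thm}\label{thm:main}
Let $M$ be a compact translation surface and let $V$ be a block with $\lambda+\rho<1$. Then for every primitive $w\in V_\Z$, almost every direction on $\til M_w$ is ergodic.
\end{thm}

Now let $K\subset[0,1]$ be a finite union of disjoint closed intervals of positive length, and let $y_1,\dots,y_k$ be their endpoints in $(0,1)$. Consider the billiard table
$$T_K=(\R\times[0,1])\smallsetminus(\Z\times K).$$
A trajectory starting in direction $\theta$ only travels in the directions $\pm\theta,\ \pi\pm\theta$. We call $\theta$ ergodic if the flow restricted to these four directions is ergodic for Lebesgue measure.

\begin{thm}\label{thm:billiard}
There is $k_0$ such that if $k\geq k_0$ and $1,y_1,\dots,y_k$ are linearly independent over $\Q$, then almost every direction on $T_K$ is ergodic.
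\end{thm}

\begin{remark}
\begin{enumerate}
\item The table of \cite{FU} is $T_{[0,l]}$. For almost every $l$, almost every direction on it is non-ergodic. The tables of Theorem \ref{thm:billiard} also unfold to unramified covers, and their exponent satisfies $1/5\leq\lambda\leq1/2+o(1)$ as $k\to\infty$.
\item In time $T$ a trajectory on $\til M_w$ visits about $T^\lambda$ levels, so it spends on average $T^{1-\lambda}$ in each. The condition $\lambda+\rho<1$ asks that returns in the larger cover $\hat x$ be rarer than this.
\item We do not construct essential values. We write the displacement as a sum of independent terms, one for each renormalization level, and treat its law like a Bernoulli convolution. Following Shmerkin \cite{Sh}, we split it into a factor of full dimension and a factor with Fourier decay. Full dimension is a version of Hochman's theorem \cite{Ho}, which we prove by summing variances as Kittle and Kogler do \cite{KK}. Fourier decay comes from the Erd\H{o}s--Kahane counting argument and the method of Avila and Forni \cite{AF}.
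\item We have not computed $k_0$, and we do not know whether the condition in Theorem \ref{thm:main} is necessary.
\end{enumerate}
\end{remark}

\subsection{Applications}
For the tables of Theorem \ref{thm:billiard} and almost every direction, almost every trajectory is dense. By the extension of Kesten's theorem in \cite{HuWe}, no trajectory is bounded.

The theorem can also be read as a statement on rotations. Let $f:\R/2\Z\to\{\pm1\}$ equal $-1$ exactly on $K\cup(-K)$. Then for almost every $\alpha$ the map
$$(y,\epsilon,n)\mapsto\bigl(y+\alpha,\ \epsilon f(y+\alpha),\ n+\epsilon\bigr)$$
of $\R/2\Z\times\{\pm1\}\times\Z$, an extension of a rotation by the infinite dihedral group, is ergodic. Indeed it is the return map of the unfolded billiard to the lines carrying the barriers.

\section{Background}

Throughout, $C$ and $c$ denote positive constants which may change from line to line.

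\subsection{Translation surfaces and Lyapunov exponents}
Put
$$g_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad h_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad h^-_s=\begin{pmatrix}1&0\\s&1\end{pmatrix}.$$
As usual we pass to a finite cover of the stratum which is a manifold and in which an outgoing horizontal separatrix is marked, and to the finite cover of $G$ which acts on it. We identify the cohomology of $x$ with that of $gx$, and write $\|\cdot\|_x$ for the Hodge norm. It changes by a factor at most $\|g\|$ from $x$ to $gx$ \cite{Fo}. A block is invariant under the Hodge star \cite{Fi1}. Let $\lambda=\lambda_1\geq\lambda_2\geq\dots$ be its exponents.

\begin{prop}\label{prop:facts}
Let $V$ be a block.
\begin{itemize}
\item[(i)] $\lambda_1>\lambda_2>0$.
\item[(ii)] For $\nu$-a.e.\ $x$,
$$\frac1L\int_J\log\frac{\|v\|_{g_Lh_sx}}{\|v\|_x}\,ds\longrightarrow\lambda_1\qquad(L\to\infty),$$
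uniformly in $v\in V\smallsetminus\{0\}$ and in intervals $J\subset[-1,1]$ of length one. The same holds with limit $\lambda_1+\lambda_2$ for decomposable $v\in\bigwedge^2V$, and with $g_{-L}h_s^-$ in place of $g_Lh_s$.
\item[(iii)] For a.e.\ $s$ and every $\ell>0$, the sequence $g_{j\ell}h_sM$ equidistributes to $\nu$.
\end{itemize}
\end{prop}

\begin{proof}
By \cite{EFW} the algebraic hull of the cocycle on $V$ is the Zariski closure of the monodromy, namely $\Sp(V)$. For this group there are no zero exponents \cite{Fi2}, so $\lambda_2>0$.

Consider a random walk on $G$ with a compactly supported, absolutely continuous, rotation bi-invariant law. Its exponents are proportional to ours. By \cite[Theorems 1.4--1.6 and their proofs]{EMa} its top Oseledets space has an invariant conformal structure. This structure depends only on the past of the walk, and, viewed on the quotient of $V$ by the slower directions, only on the future. So each future gives a nonzero semidefinite form on $V_x$ up to scale, and almost all of these are proportional on the top space of a given typical past. They span an invariant subbundle of $\operatorname{Sym}^2V^*$, which is irreducible under $\Sp(V)$. Hence all quadratic forms are proportional on the top space, which is therefore a line.

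For (ii), take any $v_L$ and $J_L$, and average the Dirac masses at $(g_th_sx,[v_L])\in\mathbb P(V)$ over $t\in[0,L]$ and $s\in J_L$. Any limit is invariant under the upper triangular group, and for a.e.\ $x$ it projects to $\nu$. For an irreducible cocycle such a measure is carried by the top Oseledets space \cite{BEW}. Integrating the bounded continuous function $\log(\|v\|_{g_1x}/\|v\|_x)$ gives the claim. The same argument applies to the irreducible complement of the invariant line in $\bigwedge^2V$. Since $d\geq2$, a decomposable unit vector has a component of norm at least $1/\sqrt2$ there. The last variant follows by conjugating by a rotation.

In continuous time (iii) is the theorem of Chaika and Eskin \cite{CE}. So a limit $\mu$ of the discrete averages is $g_\ell$-invariant and satisfies $\frac1\ell\int_0^\ell g_t\mu\,dt=\nu$. As $\nu$ is ergodic for $g_\ell$, we get $\mu=\nu$.
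\end{proof}

Let $D(x)=1+\operatorname{diam}x$. Let $\kappa(x)\geq1$ be least such that $|\langle v,\gamma\rangle|\leq\kappa(x)\|v\|_x$ for all $v\in V$ and all closed curves $\gamma$ of length at most $3D(x)$. A closed curve of length $AD(x)$ is a sum of $\lceil A\rceil$ such curves. In particular $\kappa$ changes by a bounded factor under a map of bounded bi-Lipschitz constant.

\begin{lem}\label{lem:closing}
Let $A\geq1$, and let $\gamma,\gamma'$ be paths with the same endpoints. Suppose $\gamma$ has length at most $AD(x)$ in $x$, and $\gamma'$ has length at most $AD(g_nx)$ in $g_nx$. Then, with $C$ absolute,
$$|\langle v,\gamma-\gamma'\rangle|\leq CA\sum_{j=0}^n\kappa(g_jx)\|v\|_{g_jx}.$$
\end{lem}

\begin{proof}
Let $\gamma_j$ be a shortest path in $g_jx$ between the two endpoints. Write $\gamma-\gamma'=(\gamma-\gamma_0)+\sum_{j<n}(\gamma_j-\gamma_{j+1})+(\gamma_n-\gamma')$, and note that $\gamma_j-\gamma_{j+1}$ has length at most $9D(g_jx)$ in $g_jx$.
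\end{proof}

\subsection{Towers}\label{sec:towers}
We recall the zippered rectangles of \cite{V}. Suppose $x$ has no horizontal or vertical saddle connection. An initial segment of the marked separatrix is {\em admissible} if one of the two vertical rays from its far endpoint hits a singularity before meeting the segment again. Let $I_t$ be the longest admissible segment of length at most $e^{-t}$, so that $I_t(x)=I_0(g_tx)$. First return to $I_t$ cuts $x$ into at most $r$ rectangles, the {\em towers of level $t$}, where $r$ depends only on the stratum.

If $t<t'$, a tower of level $t'$ runs through a sequence of towers of level $t$. We call each such crossing a {\em passage}. Its {\em class} in $H_1(x;\Z)$ is that of the vertical segment from $I_{t'}$ to the start of the passage, closed up along the separatrix. For given $t,t'$, the passages and their classes are constant near $\nu$-a.e.\ $x$.

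For a uniformly random $p\in x$, let $\sigma_t$ be the tower of level $t$ containing $p$, and let $X_{t,t'}$ be the class of the passage containing $p$. Then $X_{t,t''}=X_{t,t'}+X_{t',t''}$. Let $t_0<\dots<t_n$. A chain of passages between these levels occupies a rectangle with the width of $\sigma_{t_n}$ and the height of $\sigma_{t_0}$. Hence, {\em given the towers $\sigma_{t_i}$, the passages between successive levels are independent, uniformly distributed, and independent of the horizontal position of $p$ in $\sigma_{t_n}$.} Conditioning also on towers of lower or higher levels does not change the law of these passages.

If the forward orbit of $x$ equidistributes, its visits to a nonempty open set have gaps $o(t)$. So $\kappa(g_tx)\leq e^{o(t)}$, and towers of level $t$ have height at most $e^{t+o(t)}$. If also $\|v\|_{g_tx}\leq e^{\lambda t+o(t)}$, Lemma \ref{lem:closing} gives
\begin{equation}\label{eq:range}
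|\langle v,X_{t',t''}\rangle|\leq e^{\lambda t+o(t)}\qquad\text{for all }p\text{ and }0\leq t'<t''\leq t.
\end{equation}

\subsection{Entropy between scales}
We use Gaussian smoothing as in \cite{BV}. Let $Y$ be a real random variable with finitely many values, and $\mathcal N$ an independent standard Gaussian. Write $H$ for Shannon entropy, and $H(Y;b)$ for the mutual information of $Y$ and $Y+b\mathcal N$. For $b<b'$ put
$$H(Y;b|b')=H(Y;b)-H(Y;b'),\qquad \Def(Y;b,b')=\log\frac{b'}b-H(Y;b|b').$$
The following facts are standard.
\begin{itemize}
\item[(E1)] $H(Y;b)=H(\lfloor Y/b\rfloor)+O(1)$, and $H(Y;b)\leq\frac12\log(1+b^{-2}\Var Y)$.
\item[(E2)] $H(Y;b|b')$ and $\Def(Y;b,b')$ are nonnegative, and $\Def$ does not increase when an independent variable is added to $Y$.
\item[(E3)] Let $W$ be discrete, with $(Y,W)$ independent of $\mathcal N$, and let $Y_W$ denote $Y$ conditioned on $W$. Then
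$$0\leq H(Y;b|b')-\E H(Y_W;b|b')\leq H(W\mid Y+b'\mathcal N).$$
\end{itemize}
Indeed $\Def$ is the difference of the differential entropies of $Y+b'\mathcal N$ and $Y+b\mathcal N$, so (E2) follows from the data processing inequality. (E3) is the chain rule for mutual information.

\begin{lem}\label{lem:variance}
Let $Y_1,Y_2,\dots$ be independent, with $H(Y_j;1|R)\geq c>0$ for all $j$. Then there is $B$ such that for every $B'>B$ and all large $n$ we have $\Def(Y_1+\dots+Y_n;B,B')\leq C$, with $C$ absolute.
\end{lem}

\begin{proof}
Let $W_j=\lfloor(Y_j+a_j)/B\rfloor$. For some $a_j\in[0,B]$ the integer $W_j-\lfloor(Y_j+R\mathcal N+a_j)/B\rfloor$ has mean absolute value at most $R/B$, since this is true on average over $a_j$. For $B$ large this forces $H(W_j\mid Y_j+R\mathcal N)\leq c/2$. By (E3) and (E1), $\E\Var(Y_j\mid W_j)\geq c$.

Condition on all the $W_j$. The $Y_j$ remain independent, each lies in an interval of length $B$, and the variance $v^2$ of their sum tends to infinity almost surely. By the Berry--Esseen theorem the sum gives mass $O(B/v)$ to any interval of length $B$. So its entropy at scale $B$ is at least $\log(v/B)-C$. Once $v\geq B'$, its entropy at scale $B'$ is at most $\log(v/B')+1$. Remove the conditioning with (E3).
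\end{proof}

\section{From rare returns to ergodicity}

In this section we prove Theorem \ref{thm:main}. After rotating $M$ we may assume that it has no horizontal saddle connection, and it suffices to treat the vertical flow on $h_s\til M_w$ for a.e.\ $s\in[0,1]$. We write $x_t=g_th_sM$.

\subsection{Multiples of $w$ avoid the lattice}

\begin{prop}\label{prop:avoid}
For a.e.\ $s$ the following hold.
\begin{itemize}
\item[(a)] $\frac1t\log\|w\|_{x_t}\to\lambda$.
\item[(b)] There are $\eta,\delta>0$ such that for all large $T$ and all $\xi\in\R$ with $\dist(\xi,\Z)\geq e^{-\delta T}$, the set of $t\leq T$ with $\dist_{x_t}(\xi w,V_\Z)\geq\eta$ has measure at least $\delta T$.
\end{itemize}
\end{prop}

\begin{proof}
Implied constants depend only on $V$. Let $\vre>0$ be small. Choose $L>1/\vre$, with $e^{2L}$ an integer, and an open set $\mathcal O$ with $\nu(\mathcal O)>1-\vre$, on which the averages in Proposition \ref{prop:facts}(ii) are within $\vre$ of their limits and $\|v\|_{g_Lx}\leq e^{(\lambda+\vre)L}\|v\|_x$ for all $v\in V$. Write $\|\cdot\|_n$ for the norm at $x_{nL}$. Let
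$$d_n(z)=\frac{\|z\wedge w\|_n}{\|w\|_n},\qquad\Delta_n(z)=\log\frac{d_{n+1}(z)}{d_n(z)}\in[-L,L].$$
Thus $d_n(z)$ is the distance from $z$ to $\R w$. We set $\Delta_n=0$ on $\R w$.

Let $\mathcal F_n$ be the partition of $[0,1]$ into intervals of length $e^{-2nL}$. Call an atom {\em good} if $x_{nL}\in\mathcal O$ for some $s$ in it. As $s$ ranges over an atom, $x_{nL}$ ranges over a horocycle arc of length one. So on a good atom the mean of $\log(\|w\|_{n+1}/\|w\|_n)$ is $(\lambda+O(\vre))L$, and the mean of $\Delta_n(z)$ is $(\lambda_2+O(\vre))L$ for each $z\notin\R w$. Almost every $s$ lies in a good atom for a set of $n$ of lower density at least $1-\vre$. The law of large numbers for bounded martingale differences gives (a), since $\vre$ is arbitrary.

Now fix $\vre$. Call $n$ a {\em record} if $\|w\|_n\geq\|w\|_m$ for all $m\leq n$. By (a) and the upper bound on $\mathcal O$, records have lower density $1-O(\vre)$. Let $\vre'$ be much smaller than $\vre/L$. Choose a compact $\mathcal K\subset\MM$ whose interior has measure greater than $1-\vre'$, and $\eta<1$ such that nonzero vectors of $V_\Z$ have norm greater than $10e^L\eta$ on $\mathcal K$.

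Suppose that $N$ is large, $e^{-\vre'N}\leq|\xi|\leq\frac12$, and the set
$$\mathcal G=\{n\leq N:\ x_{nL}\in\mathcal K,\ \|\xi w-z_n\|_n\leq\eta\text{ for some }z_n\in V_\Z\}$$
has at least $(1-2\vre')N$ elements. We show that for a.e.\ $s$ this is impossible. Then $\dist(\xi w,V_\Z)>\eta$ at $\vre'N$ of the times $nL$, and (b) follows with $\eta e^{-L}$ in place of $\eta$.

If $n,n+1\in\mathcal G$ then $z_{n+1}=z_n$, by the choice of $\eta$. If $n<n'$ are records in $\mathcal G$, we claim that
\begin{equation}\label{eq:jump}
d_{n'}(z_{n'})\geq e^{-(n'-n)L}d_n(z_n).
\end{equation}
This is clear if $z_{n'}=z_n$. If it fails, then $\|z_{n'}-\xi'w\|_{n'}<\eta e^{-(n'-n)L}$ for some $\xi'$. Hence $\|(\xi-\xi')w\|_n\leq\|(\xi-\xi')w\|_{n'}\leq2\eta$. So $\|z_{n'}-z_n\|_n\leq4\eta$, and $z_{n'}=z_n$ after all.

For $n\in\mathcal G$ with $n\geq\vre N$ we have $e^{-\vre'N}\|w\|_n>\eta$. As $w$ is primitive, $z_n\notin\R w$. Then $z_n\wedge w$ is a nonzero integer vector, so $d_n(z_n)\geq ce^{-nL}$. Use this at the first record in $\mathcal G$ after $\vre N$, use $d_n(z_n)\leq1$ at the last, and use \eqref{eq:jump} across the gaps, whose total length is $O(\vre N)$. We obtain
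\begin{equation}\label{eq:nodrift}
\sum_{n\in\mathcal G,\ n\geq\vre N}\Delta_n(z_n)\leq O(\vre)LN.
\end{equation}

Next we count the possible sequences $(z_n)$. For each atom of $\mathcal F_n$, list $V_\Z$ by increasing norm $\|\cdot\|_n$ at its midpoint. If $n<n'$ are consecutive in $\mathcal G$, then $\|z_{n'}-z_n\|_n\leq2\eta e^{(n'-n)L}$. By the choice of $\eta$, this vector has rank at most $e^{O((n'-n)L)}$ in the list. The first $z_n$ has rank at most $e^{O(\vre'LN)}$ in the list for $\mathcal F_0$. So the sequence is described by a {\em code}, consisting of $\mathcal G$, the rank of the first vector, and the ranks of the jumps across gaps with $n'>n+1$. There are at most $e^{\psi N}$ codes, where $\psi\to0$ as $\vre'\to0$.

A fixed code defines vectors $z_n$ for every $s$, and $z_n$ is $\mathcal F_n$-measurable. By Azuma's inequality, the sum in \eqref{eq:nodrift} falls short of the sum of its conditional means by $\lambda_2LN/2$ with probability at most $e^{-cN}$, where $c$ depends only on $\lambda_2$. Take $\vre'$ so small that $\psi<c$. By Borel--Cantelli, for a.e.\ $s$ and large $N$ this happens for no code. But for our sequence the conditional means add up to $(\lambda_2+O(\vre))LN$. This contradicts \eqref{eq:nodrift}.
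\end{proof}

\subsection{Splitting the displacement}
For a.e.\ $x$ the vertical flow is minimal. The first return loops to the base of a tower then generate $H_1(x;\Z)$, and each occurs in every long enough trajectory. So there are $a>0$ and a nonempty relatively compact open set $\mathcal U\subset\MM$ with the following property. On $\mathcal U$ the passages between levels $0$ and $a$ are constant, and for every pair of towers of these levels, the differences of the classes of their passages generate $H_1(x;\Z)$. By compactness of $V/V_\Z$, for each $\eta'>0$ there is $c>0$ such that for $x\in\mathcal U$ and $v\in V$,
\begin{equation}\label{eq:gain}
\dist_x(v,V_\Z)\geq\eta'\implies\bigl|\E[e^{2\pi i\langle v,X_{0,a}\rangle}\mid\sigma_0,\sigma_a]\bigr|\leq1-c.
\end{equation}

Fix $\rho<\rho'<1-\lambda$, put $A=2\log r+a+2$, and fix $\ell>a$ with
\begin{equation}\label{eq:ell}
(1-\lambda-\rho')\ell>A+2.
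\end{equation}
Let $Z_j=X_{j\ell,\,j\ell+a}$ and $Y_j=X_{j\ell+a,\,(j+1)\ell}$. Let $\sigma$ be the sequence of towers containing $p$ at all the levels $j\ell$ and $j\ell+a$. Given $\sigma$, the $Y_j$ and $Z_j$ are all independent.

\begin{cor}\label{cor:fourier}
For a.e.\ $s$ there is $\delta'>0$ such that on $h_sM$, for each $n_0$, all large $N$, all $\sigma$ and all $\xi\in\R$,
$$|1-e^{2\pi i\xi}|\prod_{j=n_0}^{N-1}\bigl|\E[e^{2\pi i\xi\langle w,Z_j\rangle}\mid\sigma]\bigr|\leq e^{-\delta'N}.$$
\end{cor}

\begin{proof}
We may assume $\dist(\xi,\Z)\geq e^{-\delta\ell N}$. By Proposition \ref{prop:facts}(iii) and ergodicity of $g_\ell$, for large $R$ the times within $R$ of some $j\ell$ with $x_{j\ell}\in\mathcal U$ have lower density greater than $1-\delta/2$. By Proposition \ref{prop:avoid}(b), a fixed positive proportion of the $j<N$ satisfy both $x_{j\ell}\in\mathcal U$ and $\dist_{x_{j\ell}}(\xi w,V_\Z)\geq\eta e^{-R}$. Apply \eqref{eq:gain}.
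\end{proof}

\subsection{Full dimension}
We first study the $Y_j$ on a $\nu$-typical surface. Let $\Omega$ be the probability space of pairs $\omega=(x,p)$ with $p\in x$, and let $\tau$ be the action of $g_\ell$ on it. Then $\tau$ is ergodic. Indeed, by Mautner's lemma an invariant function is invariant under the vertical and horizontal flows of $p$, so it depends only on $x$.

Let $u=u(x)$ be a unit vector in the top Oseledets line of $V_x$, and put $b_m=\|u\|_{g_{m\ell}x}$. For $\omega\in\Omega$ we give the $Y_j$ their law conditioned on $\sigma=\sigma(p)$, and we put
$$S_{m,n}=\langle u,Y_m+\dots+Y_{n-1}\rangle.$$
Entropies of these variables are thus functions of $\omega$. The law of $S_{m,n}$ at $\omega$ is that of $\pm b_mS_{0,n-m}$ at $\tau^m\omega$. Let $\bar Y_n$ be the image of $Y_0+\dots+Y_{n-1}$ in $V^*$.

\begin{claim}\label{claim:one}
There is $c>0$ such that for infinitely many $n$, with probability at least $c$ we have $H(\bar Y_n\mid\lfloor S_{0,n}\rfloor)\geq cn$.
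\end{claim}

\begin{proof}
Let $E$ be the set of points of $x$ which have the same $\sigma_0$, the same $\sigma_{n\ell}$, and the same image of $X_{0,n\ell}$ in $V^*$ as $p$. It is a union of at most $N_T(x,p)$ passages, where $T$ is the height of $\sigma_{n\ell}$. Each has width at most $e^{-n\ell}$ and the height of $\sigma_0$. Also $T\leq ne^{n\ell}$ with probability tending to one. By the definition of $\rho$ and Markov's inequality, for infinitely many $n$ the area of $E$ is at most $e^{-(1-\rho')\ell n}$ with probability at least $c$.

Let $E'$ be the set of points which share with $p$ the $2n+1$ towers of $\sigma$ at levels in $[0,n\ell]$, and the $n$ passages defining $Z_0,\dots,Z_{n-1}$. The number $m(\omega)$ of passages of $\sigma_a$ through $\sigma_0$ is at most the ratio of their widths. So $0\leq\log m\leq a+f-f\circ g_a$, where $f$ is the logarithm of the width of $\sigma_0$. The ergodic theorem and recurrence give $\int\log m\leq a$. There are at most $r^{2n+1}$ sequences of towers, so $E'$ has area at least $e^{-An}$ with probability tending to one.

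A point of $E'$ with the same $\bar Y_n$ as $p$ lies in $E$. By conditional independence and \eqref{eq:ell}, with probability at least $c$ the value $\bar Y_n(p)$ has conditional mass at most $e^{-\lambda\ell n-2n}$. On the other hand, by \eqref{eq:range}, $\lfloor S_{0,n}\rfloor$ takes at most $e^{\lambda\ell n+o(n)}$ values. So with probability tending to one, its value at $p$ has conditional mass at least $e^{-\lambda\ell n-n}$. Thus the information of $\bar Y_n$ given $\lfloor S_{0,n}\rfloor$, which is nonnegative, is at least $n$ with probability at least $c$. Averaging with $x$ and $\sigma$ fixed proves the claim.
\end{proof}

The next step shows that this excess entropy is seen by the single functional $u$, at exponentially small scales.

\begin{claim}\label{claim:two}
There are $C,c>0$ with $\E H(S_{0,n};e^{-Cn}|1)\geq cn$ for infinitely many $n$.
\end{claim}

\begin{proof}
Suppose not. Then for each $C$, $H(S_{0,n};e^{-Cn}|1)=o(n)$ in probability.

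For $\nu$-a.e.\ $y$ and a.e.\ $(s_1,\dots,s_{2d})\in[0,1]^{2d}$, the vectors $v_i=u(h^-_{s_i}y)$ span $V$. Otherwise some $v\neq0$ would be symplectically orthogonal to $u(h_s^-y)$ for a set of $s$ of positive measure. For these $s$ the backward growth rate of $v$ is at most $\lambda_2$, and for almost all others it is at most $\lambda_1$. This contradicts Proposition \ref{prop:facts}(ii).

Let $t=Rn$, with $R$ a large constant, and take $y=g_{-t}x$ and independent uniform $s_i$. Each of the surfaces
$$x^{(i)}=g_th^-_{s_i}y=h^-_{s_ie^{-2t}}x$$
has law $\nu$, and $u_i=u(x^{(i)})$ is $\pm v_i$ divided by a number at most $e^t$. The law of $(y,s_1,\dots,s_{2d})$ does not depend on $n$. We deduce that the following three statements hold with probability tending to one.

First, $\max_i|\langle u_i,\gamma\rangle|\geq e^{-2t}$ for every integer class $\gamma$ with nonzero image in $V^*$, because the $v_i$ span.

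Second, $\|u_i-u\|_x\leq e^{-(\lambda_1-\lambda_2)t/2}$ for a suitable choice of signs. Indeed the forward orbits of $y$ and $h^-_{s_i}y$ are asymptotic, so $v_i$ has exponent $\lambda_1$ along that of $y$, and Oseledets' theorem applies. All values of $\bar Y_n$ have norm at most $e^{2\ell n}$. So for $R$ large, $S^{(i)}=\langle u_i,\bar Y_n\rangle$ is within $1$ of $S_{0,n}$.

Third, $(x,p)$ and $(x^{(i)},p)$ have the same towers and passages at all levels $\geq0$. The shear preserves the vertical foliation with its transverse measure, and it tilts the separatrix. The statement holds whenever the thin triangle between the two separatrices of width one is embedded and contains neither $p$ nor another singularity. Hence $S^{(i)}$ is the variable $S_{0,n}$ of $(x^{(i)},p)$.

By the first statement the numbers $\lfloor e^{3t}S^{(i)}\rfloor$ determine $\bar Y_n$. By the other two and (E1),
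$$H(\bar Y_n\mid\lfloor S_{0,n}\rfloor)\leq\sum_{i=1}^{2d}H(S^{(i)};e^{-3Rn}|1)+O(1)=o(n)$$
in probability. This contradicts Claim \ref{claim:one}.
\end{proof}

\begin{prop}\label{prop:full}
For a.e.\ $\omega$ and all $b<b'$, $\Def(S_{-n,n};b,b')\to0$ as $n\to\infty$.
\end{prop}

\begin{proof}
Take a large $n$ as in Claim \ref{claim:two}. We have $b_{-m}=e^{-\lambda\ell m+o(m)}$, and consecutive terms have ratio at most $e^\ell$. So for suitable constants $c',C'>0$, with probability tending to one the intervals $[b_{-m},e^\ell b_{-m}]$, $c'n\leq m\leq C'n$, cover $[e^{-Cn},e^{-cn/2}]$. The scales above $e^{-cn/2}$ contribute at most $cn/2$ to the entropy in the claim. Hence for some $m\geq c'n$,
$$\E H(S_{m,m+n};1|e^\ell)=\E H(S_{0,n};b_{-m}|e^\ell b_{-m})\geq c'',$$
with $c''>0$ independent of $n$. In this way we obtain infinitely many disjoint intervals $[m,m+n)$. The entropies are at most $\ell$, so with positive probability infinitely many of them exceed $c''/2$.

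By (E2) the limit $\Def_\omega(b,b')$ of $\Def(S_{-n,n};b,b')$ exists. It is a measure on the set of scales, bounded by $db/b$, and $\Def_{\tau^m\omega}(b,b')=\Def_\omega(b_mb,b_mb')$. By Lemma \ref{lem:variance} and (E2), $\Def_\omega(1,\infty)<\infty$ with positive probability, hence almost surely by ergodicity. As $b_m\to\infty$, we get $\Def_{\tau^m\omega}(b,\infty)\to0$. The law of this quantity does not depend on $m$, so it vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a typical $s$ and an integer $n_0\geq0$. On $h_sM$, let $\mu_Y$ and $\mu_Z$ be the laws, given $\sigma$, of $\sum\langle w,Y_j\rangle$ and $\sum\langle w,Z_j\rangle$, with sums over $n_0\leq j<N$. By \eqref{eq:range} both are supported in an interval of $R=e^{\lambda\ell N+o(N)}$ integers.

Any limit of the empirical measures of $(x_{j\ell},[w])\in\mathbb P(V)$ is $g_\ell$-invariant and projects to $\nu$. By Proposition \ref{prop:avoid}(a) its mean exponent is $\lambda$, so it is the law of $(x,[u(x)])$. The function
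$$F_n(x,[v])=\E_\sigma\Def\bigl(\langle v,Y_{-n}+\dots+Y_{n-1}\rangle;\|v\|_x,e^\ell\|v\|_x\bigr)$$
is bounded, and continuous at almost every point for this law. By Proposition \ref{prop:full} its integral tends to $0$ as $n\to\infty$. The intervals $[\|w\|_{x_{j\ell}},e^\ell\|w\|_{x_{j\ell}}]$, for $n_0+n\leq j\leq N-n$, cover $[1,R]$ up to logarithmic length $o(N)$. By (E2), $\E_\sigma\Def(\mu_Y;1,R)=o(N)$, and therefore
$$\E_\sigma\sum_y\mu_Y(y)\log\bigl(R\mu_Y(y)\bigr)=\log R-\E_\sigma H(\mu_Y)=o(N).$$
The negative terms of the sum total at least $-1$. So if $\mu'$ is the restriction of $\mu_Y$ to $\{y:\mu_Y(y)\leq e^{\delta'N}/R\}$, then $\E_\sigma\|\mu_Y-\mu'\|_1\to0$. Write $\partial\mu(y)=\mu(y)-\mu(y-1)$. By Cauchy--Schwarz, Plancherel and Corollary \ref{cor:fourier},
$$\|\partial\mu_Z*\mu'\|_1\leq(2R)^{1/2}\,e^{-\delta'N}\bigl(e^{\delta'N}/R\bigr)^{1/2}\to0.$$
Hence the conditional law $\mu=\mu_Y*\mu_Z$ of $\langle w,X_{n_0\ell,N\ell}\rangle$ satisfies
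\begin{equation}\label{eq:tv}
\E_\sigma\|\partial\mu\|_1\to0\qquad(N\to\infty).
\end{equation}

Let $F$ be a bounded invariant function on the cover, and let $F(q,i)$ be its value on the $i$th lift of a point $q\in I_0$. Let $q_t$ be the first point of $I_t$ on the backward trajectory of $p$. Then
$$F(q_{n_0\ell},i)=F\bigl(q_{N\ell},\,i-\langle w,X_{n_0\ell,N\ell}\rangle\bigr).$$
Given the towers of $\sigma$ up to level $N\ell$, the two arguments on the right are independent. By \eqref{eq:tv}, $F(\cdot,i)-F(\cdot,i+1)$ has integral zero over the base of every tower of level $n_0\ell$, for all $i$. By invariance the same holds on each interval in which such a tower crosses $I_0$. These intervals partition $I_0$, and their lengths tend to zero as $n_0\to\infty$. So $F$ is invariant under the deck group. It descends to $M$, and by \cite{KMS} it is constant for a.e.\ $s$.
\end{proof}

\section{Many barriers and rare returns}

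In this section we prove Theorem \ref{thm:billiard}. Implied constants do not depend on $k$.

\subsection{The orbit closure}
Let $\mathcal C$ be the double of $T_K/\Z$ along its walls and barriers. It is a half-translation surface, and its orientation cover $M$ is the unfolding of $T_K/\Z$. The unfolding of $T_K$ is the connected cover $\til M_w$, where $w$ counts turns around $\R/\Z$. This class lies in the pullback $V$ of $H^1(\mathcal C;\R)$, which is rational and orthogonal to $[dx]$ and $[dy]$.

Let $\mathcal P=(\R/\Z\times\R/2\Z)/\pm1$, a flat sphere with four poles. Mapping the two copies of $T_K/\Z$ by $(x,y)\mapsto(\pm x,y)$ gives a double cover $\mathcal C\to\mathcal P$. It is branched over the points $q_i=(0,y_i)$ and over two, three or four poles. So $k\leq2d\leq k+2$.

The same construction applies to any $k$ distinct regular points on any such sphere. These data form a dense open subset of
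$$\mathcal X=(G\ltimes\R^{2k})/(\Gamma(2)\ltimes\Z^{2k}).$$
The $G$-orbit of our configuration is dense in $\mathcal X$. Indeed, in lattice coordinates $\Gamma(2)$ moves the $q_i$ to $(my_i/2,\,(1+mn)y_i/2)$, for any even $m$ and any $n$. By Kronecker's theorem we can choose first $m\neq0$ and then $n$ to approximate any configuration. So up to finite covers $\nu$ is Haar measure: the lattice is random, and {\em the points $q_i$ are independent and uniform on $\mathcal P$.}

The monodromy of $V$ has finite index in that of the family of all hyperelliptic curves of genus $d$, so it is Zariski dense \cite{AC}. Thus $V$ is a block for $k\geq3$. The quadratic differential on $\mathcal C$ has $k$ double zeros and at most four poles. By \cite[Theorem 2]{EKZ} and \cite{AMY}, the sum $\Theta=\lambda_1+\dots+\lambda_d$ is at least $\frac1{24}\sum n_j(n_j+4)/(n_j+2)$, where the $n_j$ are the orders of the singularities. So for large $k$,
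\begin{equation}\label{eq:Theta}
\Theta\geq(k-4)/8\geq k/9,
\end{equation}
and $\lambda\geq\Theta/d\geq1/5$. Theorem \ref{thm:billiard} now follows from Theorem \ref{thm:main} and:

\begin{prop}\label{prop:largek}
As $k\to\infty$ we have $\lambda\leq\frac12+o(1)$ and $\rho\to0$.
\end{prop}

By {\em time $t$} we refer to the metric of $g_tx$. Let $\operatorname{sys}(x)$ be the length of the shortest saddle connection of $\mathcal P$, with the $q_i$ marked. Then $\nu(\operatorname{sys}<b)=O(k^2b^2)$. We apply Lemma \ref{lem:closing} on $\mathcal C$, where its proof is the same. The diameter is $O(1/\operatorname{sys})$ and the cone angles are at most $4\pi$. So by the mean value inequality for holomorphic forms, $\kappa\leq C\operatorname{sys}^{-C}$, and a closed curve of length $R$ has Hodge norm at most $C(1+R)\operatorname{sys}^{-C}$.

\subsection{Random signs}
A path in $\mathcal P$ between branch points defines a cycle in $\mathcal C$, up to sign: the difference of its two lifts. Let $\gamma$ be a vertical segment, extended at both ends to branch points, and let $\Gamma$ be its cycle. Suppose $m$ of the $q_i$ are joined to $\gamma$ by disjoint horizontal {\em legs}, which meet $\gamma$ only at their feet. Cut the path at the feet, and extend the $m+1$ pieces along the legs. Their cycles $D_0,\dots,D_m$ satisfy
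\begin{equation}\label{eq:signs}
\Gamma=\sum_{i=0}^m\epsilon_iD_i,\qquad\epsilon_i=\pm1.
\end{equation}
Slide the $i$th point horizontally to the other side of $\gamma$, without crossing the extensions, and carry the cycles $D_j$ along. The two ways of passing a branch point lead to opposite sheets. So $\epsilon_i/\epsilon_{i-1}$ changes sign, and the other ratios do not. Thus independent sides give independent ratios. Among $D_1,\dots,D_{m-1}$, consecutive cycles have intersection number $\pm1$ and the others are disjoint.

\begin{proof}[Proof of the bound on $\lambda$]
For a path $\gamma$ in $\mathcal C$, let $|\gamma|$ be the supremum of $|\int_\gamma v|$ over harmonic forms with $\|v\|_x=1$. Let $\Lambda(t)$ be the supremum of $|\gamma|$ over vertical segments of length at most $e^t$. Clearly $\Lambda(t)\leq k\Lambda(t-\log k)$. The return loops to $I_t$ span homology. So, with constants depending on $x$ and $k$, $\|u\|_{g_tx}\leq C(\Lambda(t+C)+1)$ whenever $g_tx$ lies in a suitable open set. Hence $\liminf\frac1t\log\Lambda(t)\geq\lambda$ almost surely. By Fatou's lemma it suffices to show, for given $\vre$, large $k$ and then large $t$, that
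\begin{equation}\label{eq:sqrt}
\Lambda(t)\leq k^{1/2+\vre}\Lambda(t-\log k)
\end{equation}
with probability at least $1-2\vre$.

There is $m$ such that, with probability $1-\vre$ over the lattice, $\mathcal P$ has the following property at time $t$. It contains at most $m$ embedded open rectangles of area at least $1/m$, and each vertical segment of length at most one is a union of at most $m$ segments, each lying in the middle third of the width of one rectangle. This follows from compactness; near a pole we use a rectangle having the pole at the midpoint of its base.

Fix one rectangle. With probability tending to one as $k\to\infty$, the heights of the $q_i$ in it leave no gap longer than $(\log k)^2/k$. Condition on everything but the horizontal positions of these points. At time $0$ these positions vary by $O(e^{-t})$. So for large $t$, outside an event of small probability, they affect the norm $|\cdot|$ of cycles by a factor at most $2$, and legs contribute at most $1$. The cycles $D_i$ between points of consecutive heights then satisfy
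$$|D_i|\leq C(\log k)^2\bigl(\Lambda(t-\log k)+1\bigr).$$

For a vertical line in the middle third, the ratios $\epsilon_i/\epsilon_{i-1}$ are independent, with means in $[-\frac13,\frac13]$. So the Doob martingale of a sum $\sum\epsilon_iD_i$ over consecutive indices has initial value and increments $O(\max|D_i|)$. By Azuma's inequality in Hilbert space \cite{P}, the sum has norm at most $\sqrt k\log k\cdot\max|D_i|$, except with probability $O(k^{-10})$. There are at most $k^2$ ranges of indices. It is enough to consider the left edge of the middle third and the lines just to the right of each $q_i$ in it; in the latter case we condition on that point and split the sum there. A union bound gives \eqref{eq:sqrt}.
\end{proof}

\subsection{Growth in many directions}
Let $Q_j$ be the square of the Hodge norm on $V$ at time $j$. We normalize determinants so that $\det Q_j=1$, and put $\Psi_n(x)=\log\det(Q_0+Q_n)$. The following is a form of the Herman--Avila--Bochi formula \cite{AB}.

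\begin{lem}\label{lem:herman}
$\int\Psi_n\,d\nu=2\Theta\log\cosh n+2d\log2=2\Theta n+O(k)$.
\end{lem}

\begin{proof}
For a Lagrangian $E\subset V$, let $\mathrm{vol}(E)$ be the ratio of its Hodge volumes at times $n$ and $0$. By Forni's formula \cite[\S5]{Fo}, \cite{FMZ}, the average of $\log\mathrm{vol}(E)$ over all rotations of $x$ does not depend on $E$, and its $\nu$-integral is $\Theta\log\cosh n$.

Identify $V$ with $\mathbb C^d$ by the Hodge star. In suitable unitary coordinates the cocycle is $z\mapsto(\cosh B)z+(\sinh B)\bar z$, with $B$ diagonal. For $E=e^{i\phi}\R^d$ we get $\mathrm{vol}(E)=|\det(\cosh B+e^{-2i\phi}\sinh B)|$. The mean of its logarithm over $\phi$ is $\log\det\cosh B=\frac12\Psi_n-d\log2$.
\end{proof}

Let $b$ be a large integer and $L=b\lceil(\log k)^2\rceil$. For integers $t$ define
$$P_t=\sum_{j=0}^te^{(t-j)/k}\kappa(g_jx)^2Q_j,\qquad G_t=\log\frac{\det(P_{t-L}+Q_t)}{\det P_{t-L}}.$$
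By Cauchy--Schwarz, the square of the sum in Lemma \ref{lem:closing} is at most $2kP_n(v)$. The quantity $G_t$ measures how far the norm at time $t$ exceeds all norms up to time $t-L$.

\begin{lem}\label{lem:growth}
Given $\vre>0$, if $b$ and then $k$ are large, then
$$\limsup_{N\to\infty}\frac1N\sum_{L\leq t\leq N}\nu(G_t\leq\Theta L)\leq\vre.$$
\end{lem}

\begin{proof}
We use repeatedly that for $B\geq0$, the ratio $\det(A+B)/\det A$ decreases as the positive form $A$ increases. Let
$$\Sigma_t=\sum_{i=1}^{L/b}\Psi_b(g_{t-ib}x),\qquad R=\sum_{0<i<L/b}Q_{t-ib}.$$
Adding one form at a time, we find
$$G_t\leq\Psi_L(g_{t-L}x)\leq\log\det(Q_{t-L}+R+Q_t)\leq\Sigma_t.$$
Also $P_t\leq K_t(P_{t-L}+R+Q_t)$, where $K_t=e^{L/k}be^{2b}\max_{t-L<j\leq t}\kappa(g_jx)^2$ satisfies $\E\log K_t=O(\log k)$. Since $P_{t-L}\geq Q_{t-L}$, it follows that
$$\log\frac{\det P_t}{\det P_{t-L}}\leq2d\log K_t+G_t+\Sigma_t-\Psi_L(g_{t-L}x).$$
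By Lemma \ref{lem:herman} the right side has mean $\E G_t+O(kL/b)$. The left side telescopes, and $\log\det P_N\geq\Psi_N$. So its mean, averaged over $t$, is asymptotically at least $2\Theta L$. As $\E\Sigma_t=2\Theta L+O(kL/b)$, the nonnegative variable $\Sigma_t-G_t$ has mean $O(kL/b)$ on average over $t$.

The representation of $G$ on $L^2_0(\mathcal X)$ has a spectral gap independent of $k$. Indeed it is the sum of $L^2_0(G/\Gamma(2))$ and of a part without $\R^{2k}$-invariant vectors, which is tempered \cite[Ch.~V]{HT}. The function $\Psi_b$ and its Lipschitz constant along rotations are $O_b(k)$. So its correlations decay exponentially, uniformly in $k$, and $\Var\Sigma_t=O_b(k^2L)$. By \eqref{eq:Theta} and the inequalities of Markov and Chebyshev, the average in the statement is $O(1/b)+O_b(1/L)$.
\end{proof}

\subsection{Returns}
By a {\em return} we mean one of the times counted by $N_T(x,p)$. Let $\pi_t$ be the probability that there is a return $s$ with $e^t<|s|\leq e^{t+1}$.

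\begin{lem}\label{lem:noreturn}
$\limsup_N\frac1N\sum_{t\leq N}\pi_t\to0$ as $k\to\infty$.
\end{lem}

\begin{proof}
We treat $s>0$; the other case is the same. Fix $\vre$. Consider at time $t$ the vertical segments $\gamma$ in $\mathcal P$ which start at the image of $p$ and have length in $[1,e]$. There is $\delta>0$ such that, with probability $1-\vre$, the horizontal first return distances to each such $\gamma$ lie in $[\delta,1/\delta]$. This event concerns only the lattice and $p$, so $\delta$ does not depend on $k$ or $t$. We assume that it holds.

Call a configuration {\em regular} if $G_t\geq\Theta L$, and $\operatorname{sys}\geq k^{-2}$ at times $t$ and $t-L$. By Lemma \ref{lem:growth} this fails with probability at most $2\vre$, on average over $t$.

Fix $s\in[e^t,e^{t+1}]$, and let $\gamma$ be the segment which has length $s$ at time $0$. Join each of $q_2,\dots,q_k$ by a leg to the nearest point of $\gamma$ on its horizontal leaf. Condition on the lattice, $p$, $q_1$ and the feet of the legs. The points $q_2,\dots,q_k$ are then independent and uniform on disjoint horizontal segments crossing $\gamma$, and each lies on either side with probability at least $\delta^2/2$. We claim that {\em if this family contains a regular configuration $x^*$, then the conditional probability of a return within $e^{t-L}$ of $s$ is at most $e^{-ck}$,} where $c=c(\delta)>0$. Since $3e^L$ values of $s$ suffice and $L=o(k)$, the claim proves the lemma.

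At any time $j\leq t-L$, the horizontal segments are shorter than $\operatorname{sys}(g_jx^*)$ by a factor $k^2e^{-L}/\delta$, which is small. So at these times sliding the points gives $2$-bi-Lipschitz maps, and throughout the family $P_{t-L}$ is within a bounded factor of its value $P^*$ at $x^*$.

Extend both ends of $\gamma$ to $q_1$, by paths which avoid the horizontal segments and have length $O(D)$ at time $t-L$. The lift of this loop is closed, and its class is $\pm\Gamma/2$. Suppose there is a return $s'$ with $|s-s'|\leq e^{t-L}$. The trajectory up to $s'$ is homologous in $\mathcal C$ to a horizontal segment of length at most one at time $0$. The rest of the loop has length $O(D)$ at time $t-L$. By Lemma \ref{lem:closing}, $\Gamma$ lies in the ellipsoid
$$\mathcal B=\{\beta\in V^*:\ \langle v,\beta\rangle^2\leq CkP^*(v)\text{ for all }v\in V\}.$$

We estimate the probability of this from \eqref{eq:signs}, in the manner of Odlyzko \cite{O}. Let $J\subset\{1,\dots,k-2\}$ be maximal such that no nontrivial combination of the $D_i$, $i\in J$, with coefficients $0,\pm1$ lies in $\mathcal B$. When the other signs are fixed, at most one choice of $(\epsilon_i)_{i\in J}$ gives $\Gamma\in\mathcal B$. Each of these signs, given all the others, takes either value with probability at least $c(\delta)$. So $\Gamma\in\mathcal B$ has probability at most $e^{-c|J|}$. It remains to show that $|J|\geq k/20$, and for this we work at $x^*$.

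By maximality, if $v$ annihilates the $D_i$ with $i\in J$, then $\langle v,D_i\rangle^2\leq CkP^*(v)$ for all $1\leq i\leq k-2$. Drop the last of these cycles if their number is odd. Their intersection matrix is then invertible, and its inverse has entries $0,\pm1$. At time $t$ they have length $O(1/\delta)$, hence Hodge norm at most $k^C$. So $\|v\|_{g_tx^*}\leq k^C\max_i|\langle v,D_i\rangle|$ for $v$ in the span of their Poincar\'e duals, which has codimension at most $5$.

Therefore $Q_t\leq k^CP^*$ on a subspace of codimension at most $|J|+5$, while $Q_t\leq e^{2L}P^*$ on all of $V$. By the min-max principle,
$$kL/9\leq G_t\leq(|J|+5)(2L+1)+O(k\log k).$$
As $L\geq(\log k)^2$, we get $|J|\geq k/20$ for large $k$.
\end{proof}

\begin{proof}[Proof of the bound on $\rho$]
We first note that $\E[N_{eT}/N_T]\leq7$. Indeed, returns divide the times along a trajectory into discrete equivalence classes, and nearby classes are translates of each other. Cut the time axis into intervals of length $T$, and suppose a class has $a_i$ points in the $i$th interval. The sum of $N_{eT}/N_T$ over these $a_i$ points is at most $a_{i-3}+\dots+a_{i+3}$. Integrating over the classes, the integral of $N_{eT}/N_T$ over any one interval is at most $7T$. The bound follows since the flow preserves area.

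The ratio $N_{e^{t+1}}/N_{e^t}$ equals $1$ outside an event of probability $\pi_t$. By Jensen's inequality its logarithm has mean at most $\pi_t\log(7/\pi_t)$. Also $\E N_1\leq3$, because the reciprocal of the height of $\sigma_0$ has mean $|I_0|\leq1$. Sum over $t$, and apply concavity and Lemma \ref{lem:noreturn}. This gives $\rho\to0$, and completes the proofs of Proposition \ref{prop:largek} and Theorem \ref{thm:billiard}.
\end{proof}

\section{Examples}

\subsection{Tables satisfying our conditions}
Take $k\geq k_0$ even, let $y_1<\dots<y_k$ be the fractional parts of the square roots of the first $k$ primes, and let $K=[y_1,y_2]\cup\dots\cup[y_{k-1},y_k]$. Then Theorem \ref{thm:billiard} applies. The theorem puts no condition on the lengths of the barriers. So for irrational $l$, the table $T_{[0,l]}$ can be made ergodic in almost every direction by adding a fixed number of arbitrarily short barriers to each period.

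\subsection{A non-example}
For $K=[0,l]$ the surface $\mathcal C$ is a torus, so $\dim V=2$ and $V$ is not a block. The quotient $V/\R w$ is then contracted, and the proof of Proposition \ref{prop:avoid} fails, as it must in view of \cite{FU}. If $K$ has a component touching neither wall, then $d\geq2$, and for rationally independent endpoints $V$ is a block. For such tables with $k<k_0$ we have not decided whether $\lambda+\rho<1$. The same question is open for generic half-translation surfaces of genus at least two.

\end{document}
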